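# The Hughes conjecture fails for every prime p ≥ 5, and Schur's exponent conjecture fails for every prime

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every prime $p\ge5$ we construct a finite $p$-group whose Hughes subgroup is nontrivial of index $p^2$. Such groups were known only for $p\le19$. We also show that, for every prime $p$, the exponents of the Schur and Bogomolov multipliers of a finite $p$-group can exceed the exponent of the group by an arbitrarily large factor. The proofs use no machine computation.

## 1. Introduction

### The Hughes problem

The Hughes subgroup of a finite group $G$ is $H_p(G)=\langle g\in G: g^p\ne1\rangle$. In 1957 Hughes [5] asked whether $H_p(G)\neq1$ implies $|G:H_p(G)|\le p$.

The answer is yes for $p=2$ (Hughes) and for $p=3$ [14]. It is also yes for groups that are not $p$-groups [6], for metabelian $p$-groups [4], and for $p$-groups of class at most $2p-2$ [9].

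Wall [18] found a counterexample for $p=5$, and Khukhro extended this to $p=7,11$ (see [3]). Havas and Vaughan-Lee [3] reached $p=13,17,19$ by machine computation. They recorded the expectation that counterexamples exist for all $p>3$. To my knowledge, every prime $p\ge23$ was open.

**Theorem A.** *For every prime $p\ge5$ there is a 3-generator finite $p$-group $G$ of class $2p-1$ with $H_p(G)\ne1$ and $|G:H_p(G)|=p^2$.*

Thus the Hughes conjecture holds for the prime $p$ if and only if $p\le3$. By [9], the class in Theorem A is the least possible.

### Exponents of multipliers

Let $M(G)=H_2(G,\mathbb Z)$. The conjecture attributed to Schur states that $\exp M(G)$ divides $\exp G$.

Counterexamples were known for $p=2$ [1] and for $p=3,5$ [16]. As noted in [17], all of them have $\exp M(G)=p\exp G$, although that paper gives evidence for the ratio $4$ when $p=2$. The weaker bound $\exp M(G)\mid p\exp G$ has also been conjectured (see the survey [15]).

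Moravec [13, Conjecture 1.3] conjectured that $\exp B_0(G)$ divides $\exp G$, where $B_0(G)$ is the Bogomolov multiplier. For odd $p$, Xing and Zheng [19] recently proved Schur's conjecture in class at most $2p-2$ and Moravec's in class at most $2p-1$.

**Theorem B.** *For every prime $p$ and every $k\ge1$ there is a 4-generator finite $p$-group $G$ with*
$$\exp M(G)\ \ge\ \exp B_0(G)\ \ge\ p^k\exp G .$$

So all three conjectures fail for every prime. Theorem B does not decide whether $\exp M(G)$ divides $(\exp G)^2$. Nor does it decide Havas's conjecture on counterexamples of exponent $p$ (see [19]).

### Method

We use a classical mechanism that Grunenfelder, Košir, Omladič and Radjavi [2, §§4 and 6] also use to link spectra with power structure. If $P$ is a cyclic permutation matrix of size $p$ and $D$ is diagonal, then
$$(DP)^p=(\det D)\,I. \tag{1}$$
Suppose the entries of $D$ are $\zeta^{f(j)}$, where $\zeta$ is a primitive $p$-th root of unity and $f\in\mathbb F_p[j]$ has degree at most $p-1$. Then $\det D$ is determined by
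$$\sum_{j=0}^{p-1}f(j)=-\,(\text{coefficient of }j^{p-1}\text{ in }f). \tag{2}$$

In [2], polynomial phases of small degree force a regular power structure. We use the critical degree $p-1$ to prescribe an irregular one.

The main new ingredient is a function on the free group of rank two whose leading coefficient along a coset $h\langle g\rangle$ is a power of a determinant (§2). Theorem A follows in §3. In §4 we iterate (1) to prescribe power maps on quotients of surface groups, and in §5 we deduce Theorem B.

## 2. A function with prescribed leading coefficients

Let $\mathcal G$ be the group of exponentials of Lie series in $\mathbb Q\langle\!\langle x,y\rangle\!\rangle$. Write $\langle W,g\rangle$ for the coefficient of the word $W$ in $g$, extended linearly in $W$.

The functions $\alpha=\langle x,\cdot\rangle$ and $\beta=\langle y,\cdot\rangle$ are homomorphisms $\mathcal G\to\mathbb Q$. Put
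$$\bar g=(\alpha(g),\beta(g)),\qquad \det(h,g)=\alpha(h)\beta(g)-\beta(h)\alpha(g).$$

The group $SL_2(\mathbb Q)$ acts on $\mathcal G$ by linear substitutions of $x,y$. Let $\mathcal I_d$ be the set of invariant functions $\mathcal G\to\mathbb Q$ that are $\mathbb Z[1/6]$-linear combinations of products
$$\langle W_1,\cdot\rangle\cdots\langle W_r,\cdot\rangle,$$
where the words of each product contain, in total, $d$ letters $x$ and $d$ letters $y$. Clearly $\mathcal I_d\mathcal I_e\subseteq\mathcal I_{d+e}$.

**Proposition 1.** *For every even $d\ge4$ there is $\Phi_d\in\mathcal I_d$ with the following property. For all $h,g\in\mathcal G$ with $\bar g\ne0$, the function $j\mapsto\Phi_d(hg^j)$ is a polynomial of the form*
$$\det(h,g)^d\,j^d+(\text{terms of lower degree}).$$

### 2.1. Reduction to test elements

Let $A,B\in\mathbb Q$. Let $\mathbb E:\mathbb Q[z]\to\mathbb Q$ be a linear map with $\mathbb E(1)=1$ and $\mathbb E(z)=0$. Set
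$$Y=\sum_{i\ge0}\frac{\mathbb E(z^i)}{i!}\operatorname{ad}_x^i(y)=\mathbb E\big(e^{zx}ye^{-zx}\big),\qquad P=e^{-Ax}e^Ye^{Bx},\qquad t=B-A.$$
Then $\alpha(P)=t$ and $\beta(P)=1$. The *symbol* of $\Phi\in\mathcal I_d$ is $\Phi(P)$, regarded as a function of $(A,B,\mathbb E)$.

**Lemma 2.** *If $\Phi\in\mathcal I_d$ has symbol $t^d$, then $\Phi$ has the property in Proposition 1.*

*Proof.* Since $g^j=\exp(j\log g)$, the function $\Phi(hg^j)$ is a polynomial in $j$. By invariance we may assume $\bar g=(0,1)$. Then $\det(h,g)=\alpha(h)$, and
$$\log g=f(\operatorname{ad}_x)y+(\text{terms of degree at least 2 in }y)$$
for a power series $f$ with $f(0)=1$.

The substitution $y\mapsto y/j$ multiplies the value of $\Phi$ by $j^{-d}$. As $j\to\infty$, the image of $hg^j$ under this substitution converges coefficientwise to $e^{\alpha(h)x}\exp(f(\operatorname{ad}_x)y)$. Hence
$$\lim_{j\to\infty}j^{-d}\Phi(hg^j)=\Phi\big(e^{\alpha(h)x}\exp(f(\operatorname{ad}_x)y)\big).$$

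Write $f(s)=e^{cs}f_0(s)$ with $f_0(s)=1+O(s^2)$. The argument on the right equals
$$e^{(\alpha(h)+c)x}\exp(f_0(\operatorname{ad}_x)y)\,e^{-cx}.$$
This is a test element $P$ with $t=\alpha(h)$, so the limit is $\det(h,g)^d$. ∎

Let $\mathcal R_d$ be the $\mathbb Z[1/6]$-module of symbols of elements of $\mathcal I_d$. We have $\mathcal R_d\mathcal R_e\subseteq\mathcal R_{d+e}$, and every even $d\ge4$ is a sum of 4's and 6's. It therefore suffices to prove
$$t^4\in\mathcal R_4,\qquad t^6\in\mathcal R_6. \tag{3}$$

We shall use a symmetry. The anti-automorphism given by $x\mapsto-x$, $y\mapsto y$ preserves $\mathcal G$ and normalizes the action of $SL_2(\mathbb Q)$. So it preserves $\mathcal I_d$. It fixes $Y$ and interchanges $A$ and $B$ in $P$. Consequently, *the symmetric and antisymmetric parts under $A\leftrightarrow B$ of an element of $\mathcal R_d$ lie in $\mathcal R_d$.*

### 2.2. Six symbols

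Let $\omega=xy-yx$, which is fixed by $SL_2(\mathbb Q)$. Then $\langle\omega^k,\cdot\rangle\in\mathcal I_k$. The pair $(\langle\omega^kx,\cdot\rangle,\langle\omega^ky,\cdot\rangle)$ transforms like $(\alpha,\beta)$, so
$$J_k=\beta\,\langle\omega^kx,\cdot\rangle-\alpha\,\langle\omega^ky,\cdot\rangle\in\mathcal I_{k+1}.$$

For $W$ of degree $k$ in $y$, put $c_W(B)=k!\,\langle W,P\rangle$, viewed as a polynomial in $B$. Expanding $Y^k$ gives, for $W=x^{a_0}yx^{a_1}\cdots yx^{a_k}$,
$$c_W(B)=\mathbb E_{z_1}\cdots\mathbb E_{z_k}\prod_{i=0}^k\frac{(z_{i+1}-z_i)^{a_i}}{a_i!},\qquad z_0=A,\quad z_{k+1}=B.$$
It follows that
$$c_{Wx}'=c_W,\qquad c_{Wyx^a}(B)=\mathbb E\Big[c_W(z)\frac{(B-z)^a}{a!}\Big].$$

Set $T_k=c_{\omega^kx}$. Then $c_{\omega^k}=T_k'$ and $c_{\omega^ky}=\mathbb E\,T_k'$, so
$$k!\,\langle\omega^k,P\rangle=T_k'(B),\qquad (k+1)!\,J_k(P)=(k+1)T_k(B)-t\,\mathbb E\,T_k'. \tag{4}$$
Since $\omega^{k+1}x=\omega^kx\cdot yx-\omega^k\cdot yx^2$, we also have
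$$T_{k+1}(B)=\mathbb E\big[T_k(z)(B-z)-\tfrac12T_k'(z)(B-z)^2\big].$$

Put $v=\mathbb E(z^2)$ and $w=\mathbb E(z^3)$. If $T_k(z)=r+sz+cz^2$, the recursion reads
$$T_{k+1}(z)=\big(-\tfrac32sv-2cw\big)+(r+3cv)z-\tfrac12sz^2.$$
Starting from $T_0(z)=z-A$, we obtain
$$\begin{aligned}
T_1(z)&=-\tfrac32v-Az-\tfrac12z^2,\\
T_2(z)&=\tfrac32vA+w-3vz+\tfrac12Az^2,\\
T_3(z)&=\tfrac92v^2-Aw+(3vA+w)z+\tfrac32vz^2,\\
T_4'(z)&=9v^2-Aw-(3vA+w)z.
\end{aligned}$$

Write $S=A+B$, $D=AB-3v$ and $C=3vS+w$. By (4),
$$\langle\omega,P\rangle=-S,\qquad 2\langle\omega^2,P\rangle=D,\qquad 6\langle\omega^3,P\rangle=C, \tag{5}$$
$$24\langle\omega^4,P\rangle=-3vD-SC+3vS^2, \tag{6}$$
$$6J_2(P)=3w+\tfrac32vA-6vB+\tfrac32AB^2, \tag{7}$$
$$24J_3(P)=18v^2+3tw+3vA^2+9vAB+6vB^2. \tag{8}$$

### 2.3. Proof of (3)

By (5), $S\in\mathcal R_1$, $D\in\mathcal R_2$ and $C\in\mathcal R_3$.

The symmetric and antisymmetric parts of (7) are
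$$3C+\tfrac34DS-9vS\qquad\text{and}\qquad\tfrac34\,t\,(D-2v).$$
Hence $vS$ and $t(D-2v)$ lie in $\mathcal R_3$. In particular $vS^2\in\mathcal R_4$, and (6) then gives $vD\in\mathcal R_4$.

The symmetric part of (8) is $18v^2+\frac92vS^2$, so $v^2\in\mathcal R_4$.

Put $U=S^2-4D\in\mathcal R_2$, so that
$$t^2=U-12v.$$
We have shown that every quadratic monomial in $U,D,v$ lies in $\mathcal R_4$. Thus $t^4\in\mathcal R_4$.

Multiplying by $U$ or $D$, we see that every cubic monomial in $U,D,v$ other than $v^3$ lies in $\mathcal R_6$. But $\mathcal R_6$ also contains
$$\big(t(D-2v)\big)^2=(U-12v)(D-2v)^2,$$
in which $v^3$ has coefficient $-48$, a unit of $\mathbb Z[1/6]$. So $v^3\in\mathcal R_6$, and hence $t^6=(U-12v)^3\in\mathcal R_6$.

This proves (3) and Proposition 1. ∎

## 3. Proof of Theorem A

Fix $p\ge5$. Put $\Phi=\Phi_{p-1}$ and $\Gamma=\langle e^x,e^y\rangle\le\mathcal G$.

**A finite quotient.** Call a word *short* if each letter occurs in it at most $p-1$ times. The coefficients of short words in $e^{\pm x}$ and $e^{\pm y}$ are $p$-integral. The same therefore holds for every element of $\Gamma$.

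Let $\mathcal A$ be $\mathbb F_p\langle x,y\rangle$ modulo the ideal spanned by the words that are not short. Its augmentation ideal $\mathfrak a$ satisfies $\mathfrak a^{2p-1}=0$. Reducing the short coefficients modulo $p$ maps $\Gamma$ onto a subgroup $Q$ of $1+\mathfrak a$. Thus $Q$ is a finite $p$-group of class at most $2p-2$.

The functions $\alpha,\beta,\Phi$ are $p$-integral on $\Gamma$, and their reductions modulo $p$ factor through $Q$. We keep the same notation for these reductions. In particular, $\bar g\in\mathbb F_p^2$ for $g\in Q$.

**Cycle sums.** Let $h,g\in Q$. Lift them to $\Gamma$, choosing the lift of $g$ to have nonzero image in $\mathbb Z^2$. This is possible because $e^{|Q|x}$ maps to $1$ in $Q$.

For these lifts, $\Phi(hg^j)$ is a polynomial of degree at most $p-1$ with $p$-integral values at $j=0,\dots,p-1$. By Lagrange interpolation its coefficients are $p$-integral. Proposition 1 and (2) give, in $\mathbb F_p$,
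$$\sum_{j=0}^{p-1}\Phi(hg^j)=-\det(h,g)^{p-1}. \tag{9}$$

Let $\chi=(1-\alpha^{p-1})(1-\beta^{p-1})$, the indicator function of $\{h\in Q:\bar h=0\}$. If $\bar g\neq0$, the line $\bar h+\mathbb F_p\bar g$ contains $0$ exactly when $\det(h,g)=0$. Hence
$$\sum_{j=0}^{p-1}\chi(hg^j)=\begin{cases}1-\det(h,g)^{p-1},&\bar g\ne0,\\ 0,&\bar g=0.\end{cases} \tag{10}$$

Define $f:Q\to\mathbb Z/p^2$ by
$$f=1-p(\chi-\Phi).$$
The determinants in (9) and (10) cancel, and we obtain, for every $h\in Q$,
$$\sum_{j=0}^{p-1}f(hg^j)=\begin{cases}0,&\bar g\ne0,\\ p,&\bar g=0.\end{cases} \tag{11}$$

**The group.** Let $Q$ act on functions $Q\to\mathbb Z/p^2$ by $(km)(h)=m(hk)$. Let $M$ be the submodule generated by $f$, and write $N_g=1+g+\dots+g^{p-1}$.

We have $hg^jk=hk(k^{-1}gk)^j$. So (11) shows that $N_g(kf)$ is the constant function $0$ if $\bar g\ne0$, and the constant function $p$ if $\bar g=0$.

In particular, $g^p-1=(g-1)N_g$ annihilates $M$ for every $g$. Thus $Q_0=Q/Q^p$ acts on $M$. Put
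$$G=M\rtimes Q_0 .$$
This is a finite $p$-group, generated by $f$ and the images of $e^x$ and $e^y$. In it,
$$(m,g)^p=(N_gm,1).$$

Let $K$ be the kernel of the surjection $G\to\mathbb F_p^2$, $(m,g)\mapsto\bar g$. Every element outside $K$ has order $p$, so $H_p(G)\le K$.

Conversely, if $\bar g=0$ then $(f,g)^p\ne1$, so $(f,g)\in H_p(G)$. Taking $g=1$ and using normality gives $M\le H_p(G)$. It follows that $K\le H_p(G)$. Therefore $H_p(G)=K$ is nontrivial of index $p^2$.

**The class.** On $\mathcal G$, the product $\langle W,\cdot\rangle\langle W',\cdot\rangle$ is the sum of the coefficient functions of the shuffles of $W$ and $W'$. By this standard identity, $\chi-\Phi$ is the restriction to $Q$ of a linear form on $\mathcal A$.

Since $\mathfrak a^{2p-1}=0$, we get $\Delta^{2p-1}M=0$, where $\Delta$ is the augmentation ideal of $\mathbb ZQ$. Hence
$$\gamma_{2p}(G)=\Delta^{2p-1}M\rtimes\gamma_{2p}(Q_0)=1.$$
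The Hughes conjecture holds in class at most $2p-2$ [9], so $G$ has class exactly $2p-1$. ∎

## 4. Prescribing power maps of surface groups

Now let $p$ be any prime. A *surface group* means the fundamental group of a closed orientable surface of genus at least two. Its subgroups of finite index are again surface groups. Its abelianization is free abelian of rank at least four, so its homomorphisms to $\mathbb F_p$ lift to $\mathbb Z$.

Call a subgroup *open* if it contains a normal subgroup of $p$-power index. An open subgroup of an open subgroup is open.

Let $\Pi$ be a surface group and let $\varphi:\Pi\to\mathbb Z/p^m$ be a function.

* We call $\varphi$ *admissible* if it factors through a finite $p$-quotient of $\Pi$ and satisfies $\varphi(g^k)=k\varphi(g)$ for all $g\in\Pi$ and $k\in\mathbb Z$.
* Let $q$ be a power of $p$, let $N$ be an open subgroup containing all $q$-th powers, and let $\lambda:N\to\mathbb Z$ be a homomorphism. We say that $(N,\lambda)$ *realizes $\varphi$ at level $q$* if
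$$\lambda(g^q)\equiv\varphi(g)\pmod{p^m}\qquad\text{for all }g\in\Pi.$$

Replacing $N$ by its core, we may always take $N$ normal. A realizable function then factors through $\Pi/N^{p^m}[N,N]$, and is admissible.

**Proposition 3.** *Every admissible function is realizable.*

For free groups and functions $H_1(\,\cdot\,,\mathbb F_p)\to\mathbb F_p$, a statement of this kind appears in Malestein and Putman [10, §2]. Klukowski [8] gave a related construction for surface groups. We need arbitrary finite $p$-quotients and arbitrary $m$.

If $(N,\lambda)$ realizes $\varphi$ at level $q$, then
$$\big(N^p[N,N],\ \lambda/p\big) \tag{12}$$
realizes $\varphi$ at level $pq$. So finitely many realizable functions can be realized at a common level on a common subgroup. In particular, the realizable functions form an additive group.

Write $1_K$ for the indicator function of $K$.

**Lemma 4.** *Let $K$ be a normal subgroup of index $p$ in $\Pi$. If $\varphi:\Pi\to\mathbb F_p$ is realizable, then so is $1_K\varphi$.*

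*Proof.* Write $K=\ker\kappa$, where $\kappa:\Pi\to\mathbb F_p$ is a homomorphism. It is realizable at level $1$. Realize $\varphi$ and $\kappa$ by $(N,\lambda)$ and $(N,\mu)$ at a common level $q$.

Applying (12) to both pairs multiplies the integer $\langle\lambda\cup\mu,[N]\rangle$ by
$$|N:N^p[N,N]|/p^2,$$
which is divisible by $p^2$. So we may assume that the reductions $\bar\lambda,\bar\mu\in H^1(N,\mathbb F_p)$ satisfy $\bar\lambda\cup\bar\mu=0$.

Since $\kappa\ne0$, the subgroup $L=\ker\bar\mu$ has index $p$ in $N$. The transfer $H^1(L,\mathbb F_p)\to H^1(N,\mathbb F_p)$ is adjoint to restriction under the nondegenerate cup product pairings. The kernel of restriction is $\mathbb F_p\bar\mu$, so the image of the transfer is $\bar\mu^\perp$. Hence $\bar\lambda$ is the transfer of a homomorphism $\eta:L\to\mathbb F_p$.

For $r\in N\setminus L$, computing the transfer with the transversal $1,r,\dots,r^{p-1}$ gives
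$$\eta(r^p)=\bar\lambda(r).$$
This is identity (1) for the monomial representation induced from $\zeta^\eta$. For $r\in L$ we have $\eta(r^p)=0$.

Take $r=g^q$, which lies in $L$ exactly when $g\in K$. We conclude that $L$, with an integral lift of $\eta$, realizes $(1-1_K)\varphi$ at level $pq$. Subtract this function from $\varphi$. ∎

*Proof of Proposition 3.* First let $m=1$. We argue for all surface groups at once, by induction on the order of a finite $p$-quotient $Q$ through which $\varphi$ factors.

If $Q$ is cyclic, then $\varphi$ is a homomorphism, and is realizable at level $1$.

Otherwise $Q$ maps onto $C_p\times C_p$. Let $K_0,\dots,K_p\le\Pi$ be the preimages of its subgroups of order $p$. Then $\sum_i1_{K_i}\equiv1\pmod p$. So it suffices to realize $1_K\varphi$ for each $K=K_i$.

By induction, $\varphi|_K$ is realized on $K$ by some $(N,\lambda)$, at some level $q$. For every $g\in\Pi$ we have $g^p\in K$. Hence $g^{pq}\in N$, and
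$$\lambda(g^{pq})\equiv\varphi(g^p)=0\pmod p.$$
Therefore $(\lambda^{-1}(p\mathbb Z),\lambda/p)$ realizes a function $\psi$ on all of $\Pi$, at level $pq$. For $g\in K$ we have $\lambda(g^{pq})/p=\lambda(g^q)$, so $\psi|_K=\varphi|_K$. By Lemma 4, $1_K\varphi=1_K\psi$ is realizable.

Now let $m>1$ and use induction on $m$. Realize $\varphi\bmod p$ by $(N,\lambda)$ at level $q$, and put $\varphi_1(g)=\lambda(g^q)\bmod p^m$. Then $\varphi_1$ is realizable, and $\varphi-\varphi_1=p\varphi_2$ for an admissible function $\varphi_2:\Pi\to\mathbb Z/p^{m-1}$. If $(N_2,\lambda_2)$ realizes $\varphi_2$, then $(N_2,p\lambda_2)$ realizes $p\varphi_2$. So $\varphi$ is realizable. ∎

## 5. Proof of Theorem B

Put $m=k+3$. Let $F$ be free on $a_1,\dots,a_4$, and set
$$\rho=[a_1,a_2][a_3,a_4],\qquad \Pi=F/\langle\!\langle\rho\rangle\!\rangle.$$
The same relator underlies the examples in [1, 16].

### 5.1. A class function that detects the relator

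Let $V=\mathbb Z^4$, with basis $e_1,\dots,e_4$. Make $\mathcal H=V\times\Lambda^2V$ into a group by
$$(\xi,u)(\xi',u')=(\xi+\xi',\ u+u'+\xi\wedge\xi').$$
In this group $(\xi,u)^n=(n\xi,nu)$. Conjugation fixes $\xi$ and changes $u$ by an element of $\xi\wedge V$.

Map $F$ to $\mathcal H$ by $a_i\mapsto(e_i,0)$, and write $(\xi,u)$ for the image of $g\in F$. The image of $\rho$ is the central element $(0,2\theta)$, where
$$\theta=e_1\wedge e_2+e_3\wedge e_4.$$
Let $\bar u$ be the class of $u$ in the lattice $\Lambda^2V/\mathbb Z\theta$. Then $(\xi,\bar u)$ depends only on the image of $g$ in $\Pi$.

Let $\varepsilon:\Lambda^2V\to\mathbb Z$ be the coefficient of $e_1\wedge e_2$, so that $\varepsilon(\theta)=1$. Let $\nu$ denote the $p$-adic valuation on a lattice, with $\nu(0)=\infty$.

For $\xi\ne0$ write $\xi=p^{\nu(\xi)}\xi_0$. Choose a linear map $\Omega_\xi:\Lambda^2V\to\mathbb Z/p^m$ with
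$$\Omega_\xi(\theta)=1,\qquad \Omega_\xi(\xi_0\wedge V)=0,$$
making the choice depend only on the subgroup generated by $\xi_0$ in $V/p^mV$.

Such a map exists. Indeed, $\Lambda^2\big(V/(p^mV+\mathbb Z\xi_0)\big)$ is a free $\mathbb Z/p^m$-module. The image of $\theta$ in it is nonzero modulo $p$, because $\theta\bmod p$ has rank four and so is not of the form $\xi_0\wedge\xi'$.

The map $\Omega_\xi-\varepsilon$ kills $\theta$. We can therefore define $\psi:\Pi\to\mathbb Z/p^m$ by
$$\psi(g)=\begin{cases}(\Omega_\xi-\varepsilon)(\bar u),&\text{if }\nu(\xi)<\nu(\bar u)+m,\\ 0,&\text{otherwise.}\end{cases} \tag{13}$$

**Lemma 5.** *The function $\psi$ is admissible. The function $\varphi(g)=\varepsilon(u)+\psi(g)\in\mathbb Z/p^m$ is a class function on $F$, and $\varphi(\rho)=2$.*

*Proof.* Replacing $g$ by $g^n$, with $n\ne0$, preserves both $\Omega_\xi$ and the inequality in (13). Also $\psi(1)=0$. So $\psi(g^n)=n\psi(g)$ for all $n$.

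If $\nu(\bar u)\ge m$, then $\psi(g)=0$. If $\nu(\bar u)<m$, the first case of (13) requires $\nu(\xi)<2m$. It follows that $\psi(g)$ depends only on $(\xi,\bar u)$ modulo $p^{3m}$. Thus $\psi$ is admissible.

Suppose the inequality in (13) fails for $g$. Then $\xi\in p^mV$, and either $\xi=0$ or $\nu(\xi)>\nu(\bar u)$. So conjugation preserves both $\nu(\bar u)$ and $\varepsilon(u)\bmod p^m$. The inequality therefore fails on the whole conjugacy class of $g$, and $\varphi$ is constant on that class.

On every other class the inequality holds throughout. There $\varphi(g)=\Omega_\xi(u)$, which is invariant under conjugation.

Finally, $\varphi(\rho)=\varepsilon(2\theta)=2$. ∎

### 5.2. The Schur multiplier

By Proposition 3 and (12), we can realize $\psi$ by $(N,\lambda)$, with $N$ normal, at a level $q\ge p^m$.

Let $\mathcal H_1$ be the reduction of $\mathcal H$ modulo $qp^m$. Let $X$ be the image of $F$ in the finite $p$-group
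$$\big(\Pi/N^{p^m}[N,N]\big)\times\mathcal H_1 .$$
The image of $\rho$ is central in $X$.

Consider the elements $(n,(\xi,u))\in X$ for which $n$ comes from $N$ and both $\xi$ and $u$ are divisible by $q$. They form a subgroup containing $X^q=\langle g^q:g\in X\rangle$. On this subgroup define
$$\tau(n,(\xi,u))=\lambda(n)+\varepsilon(u)/q\ \in\mathbb Z/p^m.$$
This is a homomorphism, since the terms $\xi\wedge\xi'$ are divisible by $q^2$ and so vanish in $\mathcal H_1$. By construction,
$$\tau(g^q)=\varphi(g)\qquad(g\in F).$$

Since $\varphi$ is a class function, the restriction $\tau|_{X^q}$ is invariant under conjugation by $X$. Its kernel is therefore normal. In the quotient
$$H=X/\ker(\tau|_{X^q})$$
the subgroup $H^q$ is central.

We have $\tau(\rho^q)=2$, so $\rho^q$ has order at least $p^{m-1}>1$ in $H$. Hence $\rho$ has order at least $qp^{m-1}$ in $H$.

Let $Z=\langle\rho\rangle H^q$, a central subgroup of $H$, and put $G_0=H/Z$. The five-term exact sequence in homology shows that $M(G_0)$ maps onto $Z\cap H'$. This group contains $\rho$. Therefore
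$$\exp G_0\mid q,\qquad \exp M(G_0)\ge qp^{m-1}. \tag{14}$$

### 5.3. The Bogomolov multiplier

Write $G_0=F/R$, and put
$$R_1=R^p[R,R],\qquad G=F/R_1.$$
Then $G$ is a 4-generator finite $p$-group, and $\exp G$ divides $pq$.

Hopf's formula gives $M(G_0)=(F'\cap R)/[F,R]$. By Moravec's analogue of it [12], $B_0(G)$ is dual to
$$\widetilde B_0(G)=(F'\cap R_1)\big/\big\langle [a,b]: a,b\in F,\ [a,b]\in R_1\big\rangle,$$
which is a quotient of $M(G)$.

We claim that $[a,b]\in R_1$ implies $[a,b]\in[F,R]$. Let $S=\langle a,b\rangle R$, a free group.

Suppose that $S/R$ is not cyclic. Then there is a surjection $S\to C_p\times C_p$ that kills $R$ and sends $a,b$ to a basis. Since $S$ is free, it lifts to a homomorphism into a nonabelian group of order $p^3$. The lift sends $R$ into the centre, so it kills $R_1$. But it does not kill $[a,b]$, a contradiction.

Thus $S/R$ is cyclic, and so $a$ and $b$ commute modulo $[F,R]$. This proves the claim.

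Inclusion therefore induces a homomorphism $\widetilde B_0(G)\to M(G_0)$. Its image contains every $p$-th power, because $r\in F'\cap R$ implies $r^p\in F'\cap R_1$. By (14),
$$\exp M(G)\ge\exp B_0(G)\ge qp^{m-2}\ge p^{m-3}\exp G=p^k\exp G. \qquad∎$$

**Remark.** Both theorems are compatible with the known boundedness results. Khukhro [7] showed that the exponent of a counterexample to the Hughes conjecture is bounded in terms of $p$, and the groups in Theorem A have exponent $p^2$. Moravec [11] showed that $\exp M(G)$ is bounded in terms of $\exp G$. Theorem B shows that such a bound cannot be linear, even for $p$-groups with $p$ fixed.

## References

1. A. J. Bayes, J. Kautsky, J. W. Wamsley, *Computation in nilpotent groups (application)*, Lecture Notes in Math. 372, Springer, 1974.
2. L. Grunenfelder, T. Košir, M. Omladič, H. Radjavi, *Finite groups with submultiplicative spectra*, arXiv preprint, September 2011.
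3. G. Havas, M. Vaughan-Lee, *On counterexamples to the Hughes conjecture*, J. Algebra 322 (2009), 791–801.
4. G. T. Hogan, W. P. Kappe, *On the $H_p$-problem for finite $p$-groups*, Proc. Amer. Math. Soc. 20 (1969), 450–454.
5. D. R. Hughes, *A research problem in group theory*, Bull. Amer. Math. Soc. 63 (1957), 209.
6. D. R. Hughes, J. G. Thompson, *The $H_p$-problem and the structure of $H_p$-groups*, Pacific J. Math. 9 (1959), 1097–1101.
7. E. I. Khukhro, *Nilpotent Groups and their Automorphisms*, de Gruyter, 1993, Chapter 7.
8. A. Klukowski, *Simple closed curves, non-kernel homology and Magnus embedding*, arXiv:2304.13196.
9. I. D. Macdonald, *Solution of the Hughes problem for finite $p$-groups of class $2p-2$*, Proc. Amer. Math. Soc. 27 (1971), 39–42.
10. J. Malestein, A. Putman, *Simple closed curves, finite covers of surfaces, and power subgroups of $\mathrm{Out}(F_n)$*, arXiv:1708.06486.
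11. P. Moravec, *Schur multipliers and power endomorphisms of groups*, J. Algebra 308 (2007), 12–25.
12. P. Moravec, *Unramified Brauer groups of finite and infinite groups*, Amer. J. Math. 134 (2012), 1679–1704.
13. P. Moravec, *On the exponent of Bogomolov multipliers*, arXiv:1802.08877.
14. E. G. Straus, G. Szekeres, *On a problem of D. R. Hughes*, Proc. Amer. Math. Soc. 9 (1958), 157–158.
15. V. Z. Thomas, *On Schur's exponent property and its relation to Noether's rationality problem*, Indian J. Pure Appl. Math. 52 (2021), 729–734.
16. M. Vaughan-Lee, *Schur's exponent conjecture: counterexamples of exponent 5 and exponent 9*, Int. J. Group Theory 10 (2021).
17. M. Vaughan-Lee, *Schur's exponent conjecture II*, arXiv:2111.11098.
18. G. E. Wall, *On Hughes' $H_p$-problem*, Proc. Internat. Conf. Theory of Groups (Canberra, 1965), 1967, 357–362.
19. Z. Xing, S. Zheng, *Schur multiplier exponents of finite $p$-groups: bounds and critical-class phenomena*, arXiv:2611.11865.
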